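\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\br}[1]{\langle #1\rangle}

\title[Eventual smoothness with fractional pressure]{Eventual smoothness for solutions of the\\ Porous Medium Equation with fractional pressure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Solutions of the Caffarelli--V\'azquez equation $\partial_tu=\nabla\cdot(u\nabla(-\Delta)^{-s}u)$, $0<s<1$, propagate with finite speed, and the regularity of their free boundaries has been an open problem since the model was introduced. We prove that a weak solution which is close to a Barenblatt solution in an integral sense, and whose support is not much larger, has a $C^\infty$ free boundary a little later.

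We deduce that in dimensions $n\ge2$, for all $s$, every weak solution with bounded, compactly supported data becomes classical in finite time. From then on its support is smooth and convex, and both $u^{1/(1-s)}$ and the pressure are $C^\infty$ up to the free boundary. The time is bounded in terms of the mass and the initial radius alone. No regularity, symmetry or non-degeneracy of the data is required. The equation has no comparison principle; we replace it by a relative entropy inequality that comes from a nonlocal calibration.
\end{abstract}

\maketitle

\section{Introduction}

We study nonnegative solutions of the porous medium equation with fractional pressure,
\begin{equation}\label{eq}
\partial_tu=\nabla\cdot(u\nabla Ku),\qquad Ku=V*u,\qquad V(x)=\frac{|x|^{2s-n}}{n-2s},
\end{equation}
in $(0,\infty)\times\R^n$. Here $0<s<1$ and $n>2s$, which is no restriction if $n\ge2$. The operator $K$ is a positive multiple of $(-\Delta)^{-s}$, and the multiple only affects the unit of time. We put
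\[
a=1-s,\qquad m=1+\frac1a,\qquad j(x)=|x|^{-n-2a}.
\]
With our normalization $\nabla V=-xj(x)$, and
\begin{equation}\label{form}
\Delta Kf(x)=2a\ \mathrm{p.v.}\!\int(f(y)-f(x))j(x-y)\,dy,\qquad \int\nabla g\cdot\nabla Kf=a\,\cE(g,f),
\end{equation}
where $\cE(g,f)=\iint(g(x)-g(y))(f(x)-f(y))j(x-y)\,dx\,dy$.

In one dimension \eqref{eq} is a model for dislocations \cite{BKM}. In several dimensions it was introduced by Caffarelli and V\'azquez \cite{CV1}. They constructed weak solutions, proved finite speed of propagation, and showed that the comparison principle fails. The positivity set $\mathcal P=\{u>0\}$ of a solution with compactly supported data is thus bounded by a {\sl free boundary} $\Gamma$. Solutions are H\"older continuous \cite{CSV,CV3}. For large times they approach a self-similar solution \cite{CV2}, which is explicit \cite{BIK}; rates in one dimension were obtained in \cite{CHSV}.

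The regularity of $\Gamma$ is among the open problems of the theory, see \cite{Vaz}. To our knowledge it has not been established for general solutions at any time, apart from the logarithmic case $n=1$, $s=1/2$, which can be solved by complex analysis \cite{Bi}. The classical solutions of \cite{CJ} and the stability estimate of \cite{Ser} concern velocity fields which are Lipschitz in all of $\R^n$, and this fails already for the self-similar solution. The regularity results of \cite{Zh} and \cite{HJX} treat different situations, namely local diffusion with a nonlocal drift on the line, and fractional diffusion at a fixed boundary.

For the classical porous medium equation the picture at large times is complete. After the work \cite{CVW,Ko} on non-degenerate data, Kienzler, Koch and V\'azquez \cite{KKV} proved that all compactly supported solutions eventually have a smooth free boundary. Their idea is to compare a rough, nearly flat solution with exact smooth solutions fitted to it outside a thin boundary layer. These approximate it much better than the original front does, and the improvement can be iterated. Convergence to the Barenblatt solution then supplies the hypothesis.

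We carry this plan over to \eqref{eq}. In \cite{KKV} the solution is trapped between two smooth ones by the maximum principle, which is not available here. We use one comparison solution at a time and measure the distance to it by a relative entropy. We refit it infinitely often within a finite time interval, at the end of which the distance is zero.

\subsection{Setting, definitions and main results}
We first fix some notation.

\smallskip
\noindent$\bullet$ {\sl Scaling.} If $u$ solves \eqref{eq} and $A,R>0$, then so does
\begin{equation}\label{scal}
A\,u(AR^{2a}t,Rx).
\end{equation}

\noindent$\bullet$ {\sl The Barenblatt profile.} Let $B$ be the unit ball, and let
\[
\rho(x)=\tfrac12(1-|x|^2),\qquad M_*=\int\rho_+^a,\qquad \lambda=\frac1{n+2a}.
\]
There is $\kappa=\kappa(n,s)>0$ such that $K\rho_+^a+\frac\kappa2|x|^2$ is constant in $B$, see \cite{BIK} or Lemma \ref{chord} below. The substitution
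\begin{equation}\label{selfsim}
u(t,x)=\tfrac\lambda\kappa\,t^{-n\lambda}\,\hat u\big(\tfrac\lambda\kappa\log t,\ t^{-\lambda}x\big)
\end{equation}
transforms \eqref{eq}, after dropping the hat, into
\begin{equation}\label{conf}
\partial_tu=\nabla\cdot\big(u(\nabla Ku+\kappa x)\big),
\end{equation}
for which $\rho_+^a$ is stationary.

\begin{definition}
A weak solution of \eqref{eq} or \eqref{conf} is a nonnegative distributional solution which is weakly continuous in time and belongs to $L^\infty_t(L^1\cap L^\infty)\cap L^2_tH^a$ on bounded time intervals.

For $L\ge2$, the class $\cC_L$ consists of the weak solutions of \eqref{conf} on $[0,2]$ which have mass $M_*$, are bounded by $L$, and vanish for $|x|>L$.
\end{definition}

The solutions constructed in \cite{CV1} for bounded, compactly supported data are weak solutions in this sense. We do not need to know whether they are the only ones.

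\smallskip
\noindent$\bullet$ {\sl Closeness.} For $u\ge0$ and $q$ of either sign we define the relative entropy by
\[
e(u,q)=\frac{u^m}m-qu+\frac{q_+^{1+a}}{1+a},\qquad H(u|q)=\int e(u(x),q(x))\,dx.
\]
The function $e$ is nonnegative and convex in $q$, and it vanishes exactly when $u=q_+^a$.

\begin{definition}
A density $u$ is $(\delta,\ell)$-close to a function $q$ if $H(u|q)\le\delta^2$ and $u=0$ on $\{q<-\ell\}$.
\end{definition}

A density which is close to $\rho$ may have holes and infinitely many components.

\begin{theorem}\label{th1}
For every $L$ there are $\delta_*,\ell_*>0$ with the following property. Let $u\in\cC_L$, and let $u(0)$ be $(\delta,\ell_*)$-close to $\rho$ for some $\delta\le\delta_*$. Then $u=q_+^a$ on $[1,2]\times\R^n$, where $q$ is smooth and
\[
|\partial_t^k\partial_x^\alpha(q-\rho)|\le C(n,s,L,k,\alpha)\,\delta\qquad\text{for all }k,\alpha.
\]
The pressure $Ku$ is smooth on $\{q\ge0\}$, and the free boundary moves with the velocity $-\nabla Ku-\kappa x$.
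\end{theorem}

Our main result follows from this criterion. We write $R_B(t)=(\kappa Mt/\lambda M_*)^\lambda$ for the radius of the self-similar solution of mass $M$.

\begin{theorem}\label{th2}
Let $u$ be a weak solution of \eqref{eq} on $[0,\infty)$ whose initial datum has mass $M>0$ and is supported in $B_R(0)$. There is a constant $T(n,s)$ such that the following holds for
\[
t>T_r=T(n,s)\,M^{-1}R^{\,n+2-2s}.
\]
\begin{itemize}
\item[(i)] The free boundary $\Gamma$ is a $C^\infty$ hypersurface. The functions $u^{1/(1-s)}$ and $Ku$ are $C^\infty$ in $\mathcal P$ up to $\Gamma$. On $\Gamma$ we have $\nabla u^{1/(1-s)}\ne0$, and the outward normal velocity equals $-\partial_\nu Ku>0$.
\item[(ii)] The set $\{u(t)>0\}$ is uniformly convex, and $u(t)^{1/(1-s)}$ is strictly concave on it.
\item[(iii)] As $t\to\infty$, the difference
\[
\Big(\tfrac{\kappa t}\lambda R_B(t)^{-2a}\,u(t,R_B(t)x)\Big)^{1/a}-\rho(x)
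\]
and all its $x$-derivatives tend to zero, uniformly on the rescaled positivity set.
\end{itemize}
\end{theorem}

Some delay is unavoidable, since finite propagation keeps two distant bumps apart for a while. Unlike the flatness criterion of \cite{KKV}, Theorem \ref{th1} is global in space. We do not know whether it has a local version.

Several tools come from elsewhere. The functional $H$ is the entropy of the {\sl local} porous medium equation with exponent $m$. The idea of using it for another equation with the same profile is that of Carrillo and Toscani for thin films \cite{CT}. We find the sign of its dissipation by a calibration of the kind constructed for nonlocal functionals by Cabr\'e, Erneta and Felipe-Navarro \cite{CEF}. The comparison solutions are built from a variant of the known fact that weighted Riesz potentials on a ball preserve polynomials \cite{DKK}, and from a simple form of Bony's paralinearization \cite{Bo}.

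\subsection{Outline}
Section \ref{s2} states the improvement of closeness and the four propositions behind it. The improvement is proved in Section \ref{s3} and Theorem \ref{th1} in Section \ref{s4}. Sections \ref{s5} to \ref{s8} contain the proofs of the four propositions, and Section \ref{s9} that of Theorem \ref{th2}.

Constants $C,c>0$ depend only on $n,s,L$, and on $k$ when this is indicated. We write $q_-=\max(-q,0)$ and $\br d=1+d$.

\section{Plan of the proof. The main propositions}\label{s2}

We describe smooth profiles by displacements $\xi\in C^\infty(\bar B;\R^n)$. Let $\|\cdot\|$ and $(\cdot,\cdot)$ be the norm and scalar product of $L^2(B,\rho^adz)$. Let $\Pi_d$ be the orthogonal projection onto the polynomials of degree at most $d$ which are orthogonal to all polynomials of degree less than $d$. It acts on vector fields componentwise. The norms
\[
\|\xi\|_k^2=\sum_{d\ge0}\br d^{2k}\|\Pi_d\xi\|^2
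\]
define the topology of $C^\infty(\bar B)$, see \eqref{norms}.

We extend $\xi$ to $\R^n$, with support in $B_2$, by a fixed linear operator which is bounded in every $C^k$. Then we define
\begin{equation}\label{profile}
X(z)=z+\xi(z),\qquad J=\det DX,\qquad q[\xi]=(\rho J^{-1/a})\circ X^{-1}.
\end{equation}
Thus $q[\xi]_+^a$ is the push-forward $X_\#\rho_+^a$ and has mass $M_*$. In these coordinates \eqref{conf} reads
\begin{equation}\label{lagr}
\partial_t\xi=F(\xi):=-(\nabla\phi)\circ X\quad\text{on }\bar B,\qquad \phi=K\big(q[\xi]_+^a\big)+\tfrac\kappa2|x|^2.
\end{equation}
If $\xi$ is a smooth solution, the continuity equation shows that $q=q[\xi]$ satisfies
\begin{equation}\label{qeq}
\partial_tq=\nabla q\cdot\nabla\phi+\tfrac1a\,q\,\Delta\phi\qquad\text{on }\{q\ge0\},
\end{equation}
with derivatives taken from the inside at the boundary.

The parameters are chosen in the following order. First $\beta$ and $k_0$ are large, and then $\mu$ is small, all depending only on $n,s$. Last, $\ell_*$ is small, depending also on $L$. We call $\xi$ {\sl small} if $\|\xi\|_{k_0}\le\sqrt\mu$. Then $q[\xi]-\rho$ is small in each of the finitely many $C^k$ norms in which we shall need this. In particular $q[\xi]$ is uniformly concave.

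The heart of the matter is the next statement, in which $N=\beta(k_0+2)+1$.

\begin{proposition}[Improvement of closeness]\label{improve}
Let $u\in\cC_L$, $t_0\in[0,1]$, $\ell\le\ell_*$ and $\delta\le\ell^N$. Suppose that $u(t_0)$ is $(\delta,\ell)$-close to $q[\xi_0]$, where $\|\xi_0\|_{k_0}\le\mu$. Let $\xi(t)$ be the solution of \eqref{lagr} given by Proposition \ref{smooth}. Then there are $t_1\in[t_0,t_0+2\ell^{a/2}]$ and a polynomial field $Y$ with
\[
\|Y\|_k\le C_k\,\delta\,\ell^{-\beta(k+2)}\qquad\text{for all }k,
\]
such that $u(t_1)$ is $(\ell^{a/8}\delta,\ \ell/2)$-close to $q[\xi(t_1)+Y]$.
\end{proposition}

The first ingredient provides the comparison solutions. Since we restart infinitely often, it is important that its estimates lose neither derivatives nor constant factors.

\begin{proposition}\label{smooth}
If $\xi_0\in C^\infty(\bar B;\R^n)$ and $\|\xi_0\|_{k_0}\le\mu$, then \eqref{lagr} has a smooth solution on $[t_0,t_0+2]\times\bar B$ with $\xi(t_0)=\xi_0$. It remains small, and
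\begin{equation}\label{energy}
\frac d{dt}\|\xi\|_k^2\le C_k(1+\|\xi\|_{k-1})\|\xi\|_k^2\qquad\text{for all }k\ge k_0.
\end{equation}
\end{proposition}

We call $q(t)=q[\xi(t)]$ a {\sl comparison solution}. The second ingredient says that its front overtakes any sufficiently small mass lying just ahead of it.

\begin{proposition}\label{support}
Let $u\in\cC_L$, let $q$ be a comparison solution starting at $t_0\in[0,1]$, and let $\ell\le\ell_*$ and $\vartheta=\ell^{a/2}$. Suppose that $u(t_0)=0$ on $\{q(t_0)<-\ell\}$ and that $\|u-q_+^a\|_{L^1}\le\ell^\beta$ for $t_0\le t\le t_0+2\vartheta$. Then $u(t)=0$ on $\{q(t)<-\ell/4\}$ for $t_0+\vartheta\le t\le t_0+2\vartheta$.
\end{proposition}

The third ingredient replaces the maximum principle. Given $u$ and $q$, put
\[
U_\tau=(q+\tau)_+^a,\qquad w=u^{1/a}-q,
\]
so that $u(x)=U_{w(x)}(x)$. Writing $dU_\tau=\partial_\tau U_\tau\,d\tau$, we have for every $\sigma\in\R$
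\begin{equation}\label{eint}
e(u(x),q(x)+\sigma)=\int_\sigma^{w(x)}(\tau-\sigma)\,dU_\tau(x).
\end{equation}
We define the dissipation by
\[
I(u|q)=\iint g(x,y)\,j(x-y)\,dx\,dy,\qquad
g(x,y)=\frac1m\int_{w(y)}^{w(x)}\big(U_\tau(y)^m-u(y)^m\big)\,dU_\tau(x).
\]
Note that $g\ge0$. For small $w$, the quantity $I$ behaves like the square of a weighted $H^a$ seminorm of $w$.

\begin{proposition}\label{stable}
If $u\in\cC_L$ and $q$ is a comparison solution starting at $t_0\in[0,2]$, then
\[
H(u(t)|q(t))+\int_{t_0}^tI(u|q)\,dt'\le C\,H(u(t_0)|q(t_0))\qquad\text{for }t_0\le t\le2.
\]
For $q=\rho$ this holds with $C=1$.
\end{proposition}

The last ingredient converts a bound on the dissipation into a better profile.

\begin{proposition}\label{approx}
Let $\xi$ be small, $q=q[\xi]$, $\ell\le\ell_*$ and $\ve\le\ell^{2\beta+1}$. Let $0\le u\le L$ be a function of mass $M_*$ which vanishes on $\{q<-\ell\}$, with $H(u|q)+I(u|q)\le\ve^2$. Then there is a polynomial field $Y$ such that
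\[
\|Y\|_k\le C_k\,\ve\,\ell^{-\beta(k+1)},\qquad |q[\xi+Y]-q|\le\ell,\qquad H(u|q[\xi+Y])\le C\ell^a\ve^2.
\]
\end{proposition}

We also use an inequality of Csisz\'ar--Kullback type. If $Q-\rho$ is small in $C^1$ and $\int u=M_*$, then
\begin{equation}\label{CK}
\|u-Q_+^a\|_{L^1}\le C\,H(u|Q)^{1/2}.
\end{equation}
Indeed, $e(u,Q\pm\sigma)\ge0$ gives
\[
(Q-\sigma)_+^a-e(u,Q)/\sigma\le u\le(Q+\sigma)_+^a+e(u,Q)/\sigma.
\]
By the coarea formula the left side of \eqref{CK} is then at most $C\sigma+H/\sigma$ for $0<\sigma\le1$. We take $\sigma=H^{1/2}$, the case $H\ge1$ being trivial.

\section{Proof of Proposition \ref{improve}}\label{s3}

Let $q=q[\xi(t)]$ and $\vartheta=\ell^{a/2}$. By Proposition \ref{stable},
\[
\sup_{[t_0,t_0+2\vartheta]}H(u|q)+\int_{t_0}^{t_0+2\vartheta}I(u|q)\,dt\le C\delta^2.
\]
Hence $\|u-q_+^a\|_{L^1}\le C\delta\le\ell^\beta$ by \eqref{CK}, and Proposition \ref{support} applies. We may therefore choose $t_1\in[t_0+\vartheta,t_0+2\vartheta]$ at which $u=0$ on $\{q<-\ell/4\}$ and
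\[
H(u|q)+I(u|q)\le\ve^2:=C\delta^2\ell^{-a/2}.
\]
Since $N\ge2\beta+2$ and $\ell$ is small, $\ve\le(\ell/4)^{2\beta+1}$. Proposition \ref{approx}, with $\ell/4$ in place of $\ell$, gives a field $Y$ with the required bounds. The new profile $\tilde q=q[\xi(t_1)+Y]$ satisfies
\[
H(u(t_1)|\tilde q)\le C\ell^{a/2}\delta^2\le\ell^{a/4}\delta^2,\qquad \{\tilde q<-\ell/2\}\subset\{q(t_1)<-\ell/4\}.
\]
This is the assertion. \qed

\section{Proof of Theorem \ref{th1}}\label{s4}

\subsection{The iteration}
Let $\delta_*=\ell_*^N$, and define
\[
\ell_i=2^{-i}\ell_*,\qquad \delta_0=\delta,\qquad \delta_{i+1}=\ell_i^{a/8}\delta_i.
\]
We take $\ell_*$ so small that $\ell_*^{a/8}\le2^{-N}$ and $\sum_i2\ell_i^{a/2}\le1$. Then $\delta_i\le\ell_i^N$ for all $i$.

Starting from $t_0=0$ and $\xi_0=0$, Proposition \ref{improve} produces increasing times $t_i\le1$ and displacements $\xi_i$ such that $u(t_i)$ is $(\delta_i,\ell_i)$-close to $q[\xi_i]$. Here $\xi_{i+1}$ is obtained by solving \eqref{lagr} on $[t_i,t_{i+1}]$ and adding a field $Y_i$. The process never stops: $\|Y_i\|_{k_0}\le C\ell_i$ by the choice of $N$, so \eqref{energy} gives
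\[
\|\xi_{i+1}\|_{k_0}\le e^{C(t_{i+1}-t_i)}\|\xi_i\|_{k_0}+C\ell_i,
\]
and hence $\|\xi_i\|_{k_0}\le C\ell_*\le\mu$.

\subsection{Passage to the limit}
Since $\delta_i\le2^{-ai(i-1)/16}\delta$, the numbers $\delta_i$ decay faster than every power of $\ell_i$. Thus $\sum_i\|Y_i\|_k\le C_k\delta$ for every $k$. By \eqref{energy} and induction on $k\ge k_0$, we have $\|\xi\|_k\le C_k\delta$ along the whole piecewise smooth trajectory.

Let $t_\infty=\lim t_i\le1$, and let $\xi_\infty$ be a limit point of $(\xi_i)$ in $C^\infty(\bar B)$. By \eqref{CK} and weak continuity, $u(t_\infty)=q[\xi_\infty]_+^a$. Let $q=q[\xi(t)]$ be the comparison solution starting from $\xi_\infty$ at time $t_\infty$. Proposition \ref{stable} shows that $u=q_+^a$ on $[t_\infty,2]$.

Again $\|\xi(t)\|_k\le C_k\delta$ by \eqref{energy}. By Lemma \ref{Fprop} below, $F$ and $(Ku)\circ X$ depend smoothly on $\xi$, and $F(0)=0$. This gives the same bounds for all time derivatives of $\xi$, and the smoothness of the pressure. The estimates for $q$ follow from \eqref{profile}, and the law of motion is \eqref{lagr}. \qed

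\section{Polynomials on the ball. Proof of Proposition \ref{smooth}}\label{s5}

The linearization of \eqref{lagr} is symmetric and semibounded. We show that it also nearly preserves the degree of polynomials. These facts suffice for energy estimates of all orders.

\subsection{Polynomial approximation}
For a continuous function $b$ on $\bar B$ or $\bar B\times\bar B$, let $E_d(b)$ be its uniform distance to the polynomials of degree less than $d$, with $E_0(b)=\|b\|_\infty$. Put $|b|_k=\sup_d\br d^kE_d(b)$. Jackson's theorem says that $|b|_k\le C_k\|b\|_{C^k}$.

A polynomial $p$ of degree $d$ on $B$ satisfies Markov's inequality $\|\nabla p\|_\infty\le d^2\|p\|_\infty$, and therefore $\|p\|_\infty\le C\br d^{n+1}\|p\|$. Summing over the components $\Pi_db$ we get
\begin{equation}\label{norms}
\|b\|_k\le C_k|b|_{k+1},\qquad |b|_k+|\nabla b|_k\le C_k\|b\|_{k+r},\qquad \|b\|_{C^k}\le C_k\|b\|_{2k+r}.
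\end{equation}
Here $r=r(n,s)$ is an integer, which we shall increase finitely many times. Multiplying best approximations gives
\[
|b_1\cdots b_p|_k\le2^pp^k\sum_i|b_i|_k\prod_{l\ne i}\|b_l\|_\infty.
\]
Consequently, if $\Psi$ is analytic near $0$, then
\begin{equation}\label{moser}
|\Psi(b)-\Psi(0)|_k\le C_k|b|_k
\end{equation}
whenever $\|b\|_\infty$ is below a threshold independent of $k$. Moreover $b\mapsto\Psi(b)$ is smooth in the norm $|\cdot|_k$, with derivatives bounded on bounded sets.

Let $\pi_d$ be the analogue of $\Pi_d$ in $L^2(B,\rho^{-s}dz)$. We regard $\nabla$ as an operator from this space to $L^2(B,\rho^adz)$. Its adjoint is
\[
\nabla^*Z=-\rho^s\,\nabla\cdot(\rho^aZ)=-\rho\,\nabla\cdot Z+a\,z\cdot Z,
\]
which raises degrees by at most one. Hence $\nabla$ maps the range of $\pi_d$ into that of $\Pi_{d-1}$, and $\nabla^*\nabla$ preserves the range of $\pi_d$. On leading homogeneous parts $\nabla^*\nabla$ acts as $\frac12|z|^2\Delta+ad$. By decomposition into spherical harmonics of degree $l\le d$, its eigenvalues there are $\frac12(d-l)(d+l+n-2)+ad$. Thus
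\begin{equation}\label{bern}
ad\le\nabla^*\nabla\le Cd^2\qquad\text{on the range of }\pi_d.
\end{equation}

\subsection{Riesz potentials along chords}

\begin{lemma}\label{chord}
For a unit vector $\theta$ and $G\in C(\bar B\times\bar B)$, let
\[
T_G^\theta f(z)=\int_{\{z+\sigma\theta\in B\}}|\sigma|^{2s-1}\,G(z,z+\sigma\theta)\,(\rho^{-s}f)(z+\sigma\theta)\,d\sigma,\qquad z\in B.
\]
If $G$ and $f$ are polynomials, then $T_G^\theta f$ is a polynomial of degree at most $\deg G+\deg f$. In general, with the operator norm of $L^2(B,\rho^{-s}dz)$,
\[
|T_G^\theta f|_k\le C_k\big(|G|_k\|f\|_\infty+\|G\|_\infty|f|_k\big),\qquad \|\pi_dT_G^\theta\pi_{d'}\|\le C\,E_{|d-d'|}(G).
\]
\end{lemma}

\begin{proof}
We have $2\rho(z+\sigma\theta)=(\sigma_+-\sigma)(\sigma-\sigma_-)$, where $\sigma_++\sigma_-=-2z\cdot\theta$ and $\sigma_+\sigma_-=|z|^2-1$. For any $\sigma_-<0<\sigma_+$ there is the classical identity
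\[
\int_{\sigma_-}^{\sigma_+}\frac{|\sigma|^{2s-1}\,d\sigma}{((\sigma_+-\sigma)(\sigma-\sigma_-))^s}=\frac\pi{\sin\pi s}.
\]
(After the inversion $\sigma\mapsto1/\sigma$ it says that the fractional Poisson kernel of an interval has mass one, see \cite{La}.) For small $h$, apply it to the image of $(\sigma_-,\sigma_+)$ under $\sigma\mapsto\sigma/(1-h\sigma)$ and change variables. The result is
\[
\int_{\sigma_-}^{\sigma_+}\frac{|\sigma|^{2s-1}}{((\sigma_+-\sigma)(\sigma-\sigma_-))^s}\,\frac{d\sigma}{1-h\sigma}=\frac\pi{\sin\pi s}\big(1+2h\,z\cdot\theta+h^2(|z|^2-1)\big)^{-s}.
\]
Expanding in $h$, we see that the $i$-th moment in $\sigma$ is a polynomial in $z$ of degree at most $i$. This proves the first claim.

In particular $T_1^\theta1$ is constant. So $T_G^\theta$ has norm at most $C\|G\|_\infty$ on $L^\infty$, and by Schur's test also on $L^2(B,\rho^{-s}dz)$. The first estimate follows by approximating $G$ and $f$. The adjoint of $T_G^\theta$ has the same form, with the arguments of $G$ exchanged. Hence $\pi_dT_G^\theta\pi_{d'}=0$ when $G$ is a polynomial of degree less than $|d-d'|$, which gives the second estimate.
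\end{proof}

For a displacement $\xi$ define
\[
\cT_\xi f(z)=\int_BV(X(z)-X(z'))\,(\rho^{-s}f)(z')\,dz'.
\]
Polar coordinates around $z$ give $\cT_\xi=\frac12\int_{S^{n-1}}T^\theta_{G_\theta}\,d\theta$, where
\[
G_\theta(z,z')=V(\theta+A(z,z')\theta),\qquad A(z,z')=\int_0^1D\xi(z+h(z'-z))\,dh.
\]
Clearly $E_d(A)\le E_d(D\xi)$. If $\|D\xi\|_\infty$ is small, \eqref{moser} yields, uniformly in $\theta$,
\begin{equation}\label{Gest}
|G_\theta-V(\theta)|_k\le C_k\|\xi\|_{k+r}.
\end{equation}

\begin{lemma}\label{Fprop}
There are $r$ and $\mu_1>0$ such that the following holds on the set $\|\xi\|_r\le\mu_1$, for all $k$. The maps $(\xi,f)\mapsto\cT_\xi f$ and $F$ are smooth from $\|\cdot\|_{k+r}$ to $\|\cdot\|_k$, with derivatives bounded on bounded sets, and
\begin{equation}\label{tame}
\|F(\xi)\|_k\le C_k\|\xi\|_{k+r}.
\end{equation}
The operator $\cL_\xi=-F'(\xi)$ is symmetric, satisfies $(\cL_\xi Y,Y)\ge-C\|Y\|^2$, and
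\begin{equation}\label{band}
\|\Pi_d\cL_\xi\Pi_{d'}\|\le C_k(1+\|\xi\|_{k+r})\,\frac{\br d\br{d'}}{(1+|d-d'|)^k}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\rho^a=\rho^{-s}\rho$, we have $K(q[\xi]_+^a)\circ X=\cT_\xi\rho$ and
\[
F(\xi)=-(DX)^{-T}\nabla\cT_\xi\rho-\kappa X,\qquad F(0)=0.
\]
Smoothness and \eqref{tame} follow from \eqref{norms}, \eqref{moser}, \eqref{Gest} and Lemma \ref{chord}. In the same way $|(D^2\phi)\circ X|_k\le C_k(1+\|\xi\|_{k+r})$.

The variation of $U=X_\#\rho_+^a$ in the direction $Y$ is
\begin{equation}\label{variation}
-\nabla\cdot(U\,Y\circ X^{-1})=X_\#\big(\rho^{-s}\,\nabla^*((DX)^{-1}Y)\big).
\end{equation}
This holds in distributions, and classically inside the support. Differentiating \eqref{lagr} at interior points, we find
\[
\cL_\xi=(DX)^{-T}\,\nabla\,\cT_\xi\,\nabla^*\,(DX)^{-1}+(D^2\phi)\circ X.
\]
The operator $\cT_\xi$ is symmetric and nonnegative in $L^2(B,\rho^{-s}dz)$, because $V$ is positive definite. This proves symmetry and the lower bound.

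Multiplication by a function $b$ satisfies $\|\Pi_d\,b\,\Pi_{d'}\|\le CE_{|d-d'|}(b)$. Hence the blocks of the multiplication operators above, and those of $\cT_\xi$, are bounded by $C_k(1+\|\xi\|_{k+r})(1+|d-d'|)^{-k}$. The operators $\nabla$ and $\nabla^*$ shift the index by one and cost a factor $C\br d$, by \eqref{bern}. We multiply these block matrices. In each term we use a large exponent for the factor with the largest jump of the index, and a fixed exponent for the others. After increasing $r$ this gives \eqref{band}.
\end{proof}

\subsection{The energy estimate}
We require $k_0\ge3r+4$ and $\sqrt\mu\le\mu_1$. We claim that for small $\xi$ and $k\ge k_0$,
\begin{equation}\label{apriori}
\sum_d\br d^{2k}(\Pi_dF(\xi),\Pi_d\xi)\le C_k(1+\|\xi\|_{k-1})\|\xi\|_k^2.
\end{equation}
Write $d\sim d'$ if $\frac12\le\br d/\br{d'}\le2$. We first show that
\begin{equation}\label{para}
\Big\|\Pi_dF(\xi)+\sum_{d'\sim d}\Pi_d\cL_\xi\Pi_{d'}\xi\Big\|\le C_k\br d^{-k-1}(1+\|\xi\|_{k-1})\|\xi\|_k.
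\end{equation}
This is clear if $\br d\le16$. Otherwise split $\xi=\xi'+\xi''$, where $\xi'$ collects the components with $\br{d'}\le\br d^{3/4}$. Those with $d'\sim d$ belong to $\xi''$. By Taylor's formula,
\[
\|F(\xi)-F(\xi')+\cL_{\xi'}\xi''\|\le C\|\xi''\|_r^2\le C\br d^{-\frac34(2k-1-2r)}\|\xi\|_{k-1}\|\xi\|_k,
\]
and the exponent is at most $-k-1$. Replacing $\cL_{\xi'}$ by $\cL_\xi$ on the components $d'\sim d$ costs another $C\|\xi''\|_r^2$. For the remaining terms we use \eqref{tame} and \eqref{band} with a large exponent $p$:
\[
\|\Pi_dF(\xi')\|+\sum_{d'\not\sim d}\|\Pi_d\cL_{\xi'}\Pi_{d'}\xi''\|\le C_p\br d^{\,3-p+\frac34(p+r)}\|\xi\|.
\]
The choice $p=4k+3r+16$ proves \eqref{para}.

Now put $y_d=\br d^k\Pi_d\xi$ and $y=\sum y_d$. By \eqref{para} and the symmetry of $\cL_\xi$, the left side of \eqref{apriori} equals, up to an admissible error,
\[
-\sum_{d,d'}c_{dd'}(\cL_\xi y_{d'},y_d),\qquad c_{dd'}=\mathbf 1_{d\sim d'}\cosh\Big(k\log\frac{\br d}{\br{d'}}\Big).
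\]
For all $d,d'$ we have $|c_{dd'}-1|\le C_k(d-d')^2/(\br d\br{d'})$. By \eqref{band} with exponent $4$, replacing $c_{dd'}$ by $1$ costs at most
\[
C_k\sum_{d,d'}(1+|d-d'|)^{-2}\|y_d\|\|y_{d'}\|\le C_k\|\xi\|_k^2.
\]
What remains is $-(\cL_\xi y,y)\le C\|\xi\|_k^2$. This proves \eqref{apriori}.

To construct the solution, let $S_D=\sum_{d\le D}\Pi_d$ and solve the ordinary differential equation $\partial_t\xi=S_DF(\xi)$ with datum $S_D\xi_0$. By \eqref{apriori} with $k=k_0$, the solution stays small for two units of time if $\mu$ is small. By induction on $k$, it is bounded in every norm $\|\cdot\|_k$ uniformly in $D$, and by \eqref{tame} so is its time derivative. A subsequence converges to a solution of \eqref{lagr}, which is smooth in time because $F$ is smooth. Finally, \eqref{energy} follows from \eqref{apriori}. \qed

\section{Proof of Proposition \ref{support}}\label{s6}

\subsection{A propagation lemma}
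We treat both equations together, with $\kappa'=0$ for \eqref{eq} and $\kappa'=\kappa$ for \eqref{conf}. Since $\nabla V$ is odd, the weak formulation can be written as
\begin{equation}\label{weak}
\begin{split}
\frac d{dt}\int u\eta={}&\int u(\partial_t\eta-\kappa'x\cdot\nabla\eta)\\
&+\frac12\iint u(x)u(y)\,(\nabla\eta(x)-\nabla\eta(y))\cdot(x-y)\,j(x-y).
\end{split}
\end{equation}
The kernel of the double integral is bounded by $C\|D^2\eta\|_\infty V(x-y)$. Cutting off at infinity shows that mass is conserved. Hence \eqref{weak} holds for test functions which are constant outside a compact set.

\begin{lemma}\label{clear}
Let $u\le L$ be a weak solution on $[t_0,t_0+\vartheta]$, and let $\|u(t)-\bar u(t)\|_{L^1}\le\ve$ there. Let $0<\ell\le1$ and $\nu>0$. Let $\zeta(t,x)$ be Lipschitz, with $|\nabla\zeta|\le4$ and $\{\zeta<\ell\}$ bounded. Assume that $\bar u$ and $u(t_0)$ vanish where $\zeta>0$. Assume also that on $\{0<\zeta<\ell\}$ the function $\zeta$ is smooth in $x$ and
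\[
|D^2\zeta|\le4,\qquad \partial_t\zeta-\nabla\zeta\cdot(\nabla K\bar u+\kappa'x)\le-\nu.
\]
If $\vartheta\ve^{2s/n}\le c\ell^2$ and $\ve\le c\nu\ell^{n+1}$, then $u=0$ on $\{\zeta\ge\ell\}$.
\end{lemma}

\begin{proof}
We use a De Giorgi iteration. For $i\ge0$ put
\[
h_i=(1-2^{-i})\ell,\qquad M_i=\sup_t\int_{\{\zeta>h_i\}}u,
\]
and let $h_{-1}=-\infty$, $M_{-1}=\ve$. Fix $A\ge2^{n+2}$ with $A^{2s/n}\ge4$. It suffices to show that $M_i\le\ve A^{1-i}$ for all $i$. This is true for $i\le1$. Assume it up to the index $i+1$, where $i\ge0$.

Test with $\eta=\chi(\zeta)$, where $\chi$ increases from $0$ to $1$ on $[h_{i+1},h_{i+2}]$ and $|D^2\eta|\le C4^i\ell^{-2}$. Split $u=u'+u''$ with $u'=u\mathbf 1_{\{\zeta>h_i\}}$. As $\nabla\eta=0$ on the support of $u''$, \eqref{weak} gives
\[
\frac d{dt}\int u\eta\le\int u\,\chi'(\zeta)\big(\partial_t\zeta-\nabla\zeta\cdot(\nabla Ku''+\kappa'x)\big)+C4^i\ell^{-2}\int u'Ku'.
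\]
For $0\le l\le i$, the part of $u''-\bar u$ in $\{h_{l-1}<\zeta\le h_l\}$ has $L^1$ norm at most $M_{l-1}$. It lies at distance at least $2^{-l-3}\ell$ from $\{\zeta\ge h_{i+1}\}$. On the latter set, therefore,
\[
|\nabla K(u''-\bar u)|\le C\sum_{l=0}^iM_{l-1}(2^l/\ell)^{n+1}\le C\ve\ell^{-n-1}\le\nu/4,
\]
and the first integral is nonpositive. Since $u'\le L$, we have $Ku'\le CM_i^{2s/n}$. Hence
\[
M_{i+2}\le C\vartheta\,4^i\ell^{-2}M_i^{1+2s/n}\le C\vartheta\ell^{-2}\ve^{2s/n}\cdot\ve A^{1-i}\le\ve A^{-1-i}.\qedhere
\]
\end{proof}

As a first application take $\bar u=0$, $\ell=1$ and $\zeta=|x|-R-\nu(t-t_0)$ with $\nu$ large, on consecutive short time intervals. If $u$ and its mass are at most $L$ and $R\ge1$, we obtain
\begin{equation}\label{finite}
\operatorname{supp}u(t_0)\subset\bar B_R\quad\Longrightarrow\quad\operatorname{supp}u(t)\subset\bar B_{R+1+C(t-t_0)}.
\end{equation}

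\subsection{The velocity outside a smooth front}
Let $q$ be a comparison solution and $\bar u=q_+^a$. Since $\bar u\in C^a$, we have $K\bar u\in C^{1,s}(\R^n)$. So the function
\[
\mathcal R=\partial_tq-\nabla q\cdot(\nabla K\bar u+\kappa x)
\]
is continuous, and it vanishes on $\{q=0\}$ by \eqref{qeq}. We claim that
\begin{equation}\label{drift}
\mathcal R\ge c|q|^s\qquad\text{on }\{-c\le q\le0\}.
\end{equation}

Let $x_0$ be a point of the front, with outer normal $\mathbf n$. For $h>0$,
\[
h^aD^2K\bar u(x_0+h\mathbf n)=\int D^2V(\mathbf n-y)\,h^{-a}\bar u(x_0+hy)\,dy.
\]
By concavity, $h^{-a}\bar u(x_0+hy)$ is at most $|\nabla q(x_0)|^a(-y\cdot\mathbf n)_+^a$, which is integrable against $|D^2V(\mathbf n-y)|$. It converges to this function as $h\to0$, locally uniformly in $y$ and uniformly in $q$ and $x_0$.

The matrix $\int D^2V(\mathbf n-y)(-y\cdot\mathbf n)_+^a\,dy$ equals $c_0\,\mathbf n\otimes\mathbf n$, because tangential derivatives integrate to zero. Its trace $c_0$ is positive, because $\Delta V=2aj>0$ away from the origin. Integrating in $h$ we get
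\[
\nabla K\bar u(x_0+h\mathbf n)=\nabla K\bar u(x_0)+\frac{c_0}s|\nabla q(x_0)|^ah^s\,\mathbf n+o(h^s).
\]
The functions $\partial_tq$ and $\nabla q$ are uniformly Lipschitz, and $\nabla q(x_0)=-|\nabla q(x_0)|\mathbf n$. This proves \eqref{drift}.

\subsection{Conclusion}
Put
\[
h(t)=\max\big\{\ell/8,\ \ell-\ell(t-t_0)/\vartheta\big\},\qquad \zeta=\min\{-q-h(t),1\}.
\]
Since $1-a/2>s$, on $\{0<\zeta<\ell/8\}$ we have
\[
\partial_t\zeta-\nabla\zeta\cdot(\nabla K\bar u+\kappa x)=-\mathcal R-h'\le-c\ell^s+\ell^{1-a/2}\le-\tfrac c2\ell^s.
\]
We apply Lemma \ref{clear} on $[t_0,t_0+2\vartheta]$, with $\ve=\ell^\beta$ and with $\ell/8$ in place of $\ell$. Its smallness conditions hold if $\beta>\max(n/s,n+2)$. For $t\ge t_0+\vartheta$ it gives $u=0$ on $\{q\le-\ell/4\}$. \qed

\section{Proof of Proposition \ref{stable}}\label{s7}

\subsection{The entropy identity}
Every compactly supported weak solution satisfies, for $p\ge2$,
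\begin{equation}\label{Lp}
\frac d{dt}\int u^p=-(p-1)\,a\,\cE(u^p,u)+(p-1)\,n\kappa'\int u^p,
\end{equation}
in integrated form between any two times. The proof is the commutator argument of \cite{CET}. Let $b=\nabla Ku+\kappa'x$, and let the subscript $\ve$ denote convolution in space with an even mollifier. Then
\[
\partial_tu_\ve=\nabla\cdot(u_\ve b_\ve+R_\ve),\qquad R_\ve=(ub)_\ve-u_\ve b_\ve.
\]
As $u$ is bounded and $\|\nabla Ku\|_{\dot H^s}\le C\|u\|_{H^a}$, we have $\|R_\ve\|_{L^2_{t,x}}=O(\ve^s)$. On the other hand $\|\nabla u_\ve\|_{L^2_{t,x}}=o(\ve^{-s})$. So the contribution of $R_\ve$ tends to zero when we test with $pu_\ve^{p-1}$. The other term is the right side of \eqref{Lp} for $u_\ve$. It converges, because $u_\ve\to u$ strongly and $u_\ve^p\to u^p$ weakly in $L^2_tH^a$.

Now let $u$ and $q$ be as in the proposition. By concavity,
\[
\gamma(x,y):=-(\nabla q(x)-\nabla q(y))\cdot(x-y)\ge0.
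\]
Combining \eqref{Lp} for $p=m$ with \eqref{weak} for $\eta=q$, we get
\begin{equation}\label{dH}
\frac d{dt}H(u|q)=-\mathcal D(u)-\int\partial_tq\,(u-U_0),
\end{equation}
where
\begin{gather*}
\mathcal D(u)=\iint\Lambda(u(x),u(y))\,j(x-y)-\kappa\int\Big(\frac n{1+a}u^m+u\,x\cdot\nabla q\Big),\\
\Lambda(u_1,u_2)=\frac1m(u_1^m-u_2^m)(u_1-u_2)-\frac12\gamma(x,y)\,u_1u_2.
\end{gather*}
We shall use the identity
\begin{equation}\label{gradU}
\nabla U_\tau^m=(1+a)\,U_\tau\nabla q,\qquad am=1+a.
\end{equation}
Together with \eqref{form} it gives
\[
\frac1m\cE(U_0^m,U_0)=\int U_0\nabla q\cdot\nabla KU_0=\frac12\iint\gamma\,U_0(x)U_0(y)\,j(x-y).
\]
It also shows that the local term of $\mathcal D(U_0)$ vanishes. Thus $\mathcal D(U_0)=0$.

\subsection{The calibration}
The decisive fact is the sign
\[
-\partial_1\partial_2\Lambda=u_1^{m-1}+u_2^{m-1}+\tfrac12\gamma\ge u_2^{m-1}.
\]
Fix $x,y$, and write $\partial_i\Lambda[\tau]$ for $\partial_i\Lambda(U_\tau(x),U_\tau(y))$. Join $(0,0)$ to $(u(x),u(y))$ by following the curve $(U_\tau(x),U_\tau(y))$ up to $\tau=\min(w(x),w(y))$, and then moving in one variable only. This gives
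\begin{equation}\label{calib}
\Lambda(u(x),u(y))=\int_{-\infty}^{w(x)}\partial_1\Lambda[\tau]\,dU_\tau(x)+\int_{-\infty}^{w(y)}\partial_2\Lambda[\tau]\,dU_\tau(y)+G(x,y),
\end{equation}
with
\[
G(x,y)=\iint_\triangle(-\partial_1\partial_2\Lambda)(U_\tau(x),U_\sigma(y))\,dU_\sigma(y)\,dU_\tau(x).
\]
Here $\triangle$ is the triangle in which $\tau$ lies between $w(y)$ and $w(x)$, and $\sigma$ between $w(y)$ and $\tau$. Keeping only the term $U_\sigma(y)^{m-1}$ and integrating in $\sigma$, we obtain $G\ge g$.

We multiply \eqref{calib} by $j(x-y)$ and integrate over $|x-y|>\ve$. The first two terms on the right contribute equally, by symmetry. They involve only bounded values of $x$ and $\tau$ with $Q:=q(x)+\tau>0$. For these,
\[
2\,\partial_1\Lambda[\tau]=2Q\big(U_\tau(x)-U_\tau(y)\big)+\frac2m\big(U_\tau(x)^m-U_\tau(y)^m\big)-\gamma\,U_\tau(y).
\]
The truncated $y$-integrals of all three terms are bounded uniformly in $\ve,x,\tau$. For the first, use $|D^2U_\tau|\le CQ^{a-2}$ where $|x-y|\le cQ$, and $U_\tau\in C^a$ elsewhere; this gives the bound $CQ^{1-a}$. For the second, use $U_\tau^m\in C^{1,a}$ and $1+a>2a$. For the third, use $\gamma\le C|x-y|^2$. By \eqref{form} and \eqref{gradU}, their limits as $\ve\to0$ are
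\[
-\tfrac1aQ\,\Delta KU_\tau,\qquad -\nabla\cdot K(U_\tau\nabla q),\qquad \nabla\cdot K(U_\tau\nabla q)-\nabla q\cdot\nabla KU_\tau.
\]
We therefore introduce the bounded function
\[
\cF_\tau=\nabla q\cdot\nabla\phi_\tau+\tfrac1a(q+\tau)\Delta\phi_\tau,\qquad \phi_\tau=KU_\tau+\tfrac\kappa2|x|^2.
\]
Its terms containing $\kappa$ account for the local term of $\mathcal D$, since $\int_{-\infty}^wQ\,dU_\tau=u^m/m$. By dominated and monotone convergence,
\[
\mathcal D(u)=\iint G\,j-\int\!\!\int_{-\infty}^{w(x)}\cF_\tau(x)\,dU_\tau(x)\,dx.
\]
The same computation applies to $U_0$, with $w$ replaced by $0$ and $G=0$. We subtract the two formulas and use $\mathcal D(U_0)=0$ and \eqref{dH}:
\begin{equation}\label{master}
\frac d{dt}H(u|q)+I(u|q)\le\int\!\!\int_0^{w(x)}(\cF_\tau-\partial_tq)\,dU_\tau\,dx.
\end{equation}

If $q=\rho$, each nonzero $U_\tau$ has the form $R^{2a}\rho_+^a(x/R)$. Then $\phi_\tau$ is constant on its support, and the right side of \eqref{master} vanishes. In general, by \eqref{eint} and Gronwall's lemma, it remains to show that
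\begin{equation}\label{Lip}
|\cF_\tau(x)-\partial_tq(x)|\le C|\tau|\qquad\text{if }q(x)+\tau>0.
\end{equation}
Both functions are bounded, so only small $\tau$ need be considered.

\subsection{Dependence on $\tau$}\label{param}
We use a parametrization from \cite{KKV}. Suppose that $Q-\rho$ is small in $C^k$, and let $\omega=(2Q+|x|^2)^{1/2}$. Then $Q=\omega^2\rho(x/\omega)$, and $x\mapsto x/\omega(x)$ maps $\{Q\ge0\}$ diffeomorphically onto $\bar B$. Its inverse $\Phi$ is $C^k$-close to the identity, and
\[
(KQ_+^a)\circ\Phi=\cT_{\Phi-\mathrm{id}}\big(\rho\,(\omega\circ\Phi)^{2a}\det D\Phi\big).
\]
Take $Q=q+\tau$. If $k_0$ is large, Lemma \ref{Fprop} and \eqref{norms} show that the right side is a Lipschitz function of $\tau$ with values in $C^3(\bar B)$. Hence $\cF_\tau(x)$ is Lipschitz in $(x,\tau)$ on $\{q+\tau\ge0,\ |\tau|\le c\}$.

By \eqref{qeq}, $\cF_0=\partial_tq$ on $\{q\ge0\}$. This proves \eqref{Lip} if $q(x)\ge0$. If $-\tau<q(x)<0$, there is a point $x'$ with $q(x')=0$ and $|x-x'|\le C\tau$. We compare both $\cF_\tau(x)$ and $\partial_tq(x)$ with $\cF_0(x')=\partial_tq(x')$, and \eqref{Lip} follows again. \qed

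\section{Proof of Proposition \ref{approx}}\label{s8}

\subsection{Averaging from the inside}
For $x\in\Omega=\{q\ge-2\ell\}$, let $B(x)$ be the ball of radius $\ell$ around $(1-12\ell)x$. We use the concavity of $q$, together with $q(0)\ge5/12$ and $|\nabla q|\le2$ near $\Omega$. For $y\in B(x)$ they give
\begin{equation}\label{inside}
q(y)\ge\tfrac12q_+(x)+\ell,\qquad |x-y|\le C\ell.
\end{equation}
By \eqref{eint} and $u\le L$, we have $e(u,q)\ge cw^2$ on $\{q>0\}$. Hence $\|w\|_{L^2(\{q>0\})}\le C\ve$, and the set
\[
S=\{q\ge\ell,\ |w|\le\ell/2\}
\]
fills $\{q\ge\ell\}$ up to a set of measure $C\ve^2\ell^{-2}$, which is much smaller than $\ell^n$.

Fix a nonnegative bump function $\varphi\in C_c^\infty(B)$. Let $\nu_x$ be the probability measure proportional to $\mathbf 1_S(y)\,\varphi\big((y-(1-12\ell)x)/\ell\big)\,dy$, and put
\[
\psi(x)=\int w\,d\nu_x.
\]
The density of $\nu_x$ is at most $C\ell^{-n}$, and $\|\psi\|_{C^k(\Omega)}\le C_k\ve\ell^{-n-k}$.

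Let $y\in S\cap B(x)$ and $v=q(y)+w(y)$, so that $v\ge q(y)/2\ge\ell/2$. If $q(x)+\tau>0$, then $w(y)-\tau\le\ell/2+q(x)\le4v$ by \eqref{inside}. Therefore
\[
|U_\tau(y)^m-u(y)^m|=\big|(v+\tau-w(y))_+^{1+a}-v^{1+a}\big|\ge\tfrac14v^a\,|\tau-w(y)|.
\]
In view of \eqref{eint} this means that
\[
g(x,y)\ge c\,\ell^a\,e\big(u(x),q(x)+w(y)\big).
\]
Jensen's inequality now gives
\begin{equation}\label{gain}
\int_\Omega e(u,q+\psi)\le C\ell^{-n-a}\int_\Omega\int_{B(x)}g\,dy\,dx\le C\ell^aI(u|q).
\end{equation}

We multiply $\psi$ by a smooth function of $q/\ell$ which equals $1$ on $\{q\ge-\ell\}$ and vanishes outside $\Omega$, and we keep the name $\psi$. The $C^k$ bounds persist for the finitely many $k$ used below. On $\{q<-\ell\}$ we have $u=0$ and $q+\psi<0$. So $q_1=q+\psi$ satisfies
\begin{equation}\label{H1}
H(u|q_1)\le C\ell^a\ve^2.
\end{equation}

\subsection{Realization by a displacement}
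By \eqref{variation}, the variation $\dot q$ of $q[\xi]$ in the direction $Y$ is given on $\bar B$ by
\begin{equation}\label{qdot}
a\,J^{1/a}\,\dot q\circ X=\nabla^*\big((DX)^{-1}Y\big).
\end{equation}
We want $\dot q$ to be close to $\psi$, and so we set $f=aJ^{1/a}\psi\circ X$.

The mean value $\pi_0f$ is small. Indeed, Taylor's formula in the parametrization of Section \ref{param} gives
\[
\int_Bf\rho^{-s}=a\int_{\{q>0\}}q^{a-1}\psi=\int(q_1)_+^a-M_*+O(\|\psi\|_{C^2}^2).
\]
Since $\int u=M_*$, we get from \eqref{CK} and \eqref{H1} that $|\pi_0f|\le C\ell^{a/2}\ve$.

By \eqref{bern}, the field $Z=\sum_{d\ge1}\nabla(\nabla^*\nabla)^{-1}\pi_df$ satisfies $\nabla^*Z=f-\pi_0f$ and $\|Z\|_k\le C_k|f|_{k+1}$. We define
\[
Y^0=DX\,Z,\qquad Y=\sum_{\br d\le\ell^{-\beta}}\Pi_dY^0.
\]
By \eqref{norms} there are $k_1,k_2$, depending only on $n,s$, such that $\|\cdot\|_{C^3}\le C\|\cdot\|_{k_1}$ and
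\[
\|Y^0\|_{k_1+1}\le C\|\psi\|_{C^{k_2}}\le C\ve\ell^{-n-k_2}.
\]
We require $\beta\ge n+k_2+1$. Then
\[
\|Y-Y^0\|_{C^3}\le C\ell\ve,\qquad \|Y\|_{C^3}\le C\ve\ell^{-\beta},\qquad \|Y\|_k\le C\ve\ell^{-\beta(k+1)}.
\]
In particular $q_2=q[\xi+Y]$ satisfies $\|q_2-q\|_{C^1}\le C\ve\ell^{-\beta}\le\ell$.

On $\{q\ge0\}$, Taylor's formula and \eqref{qdot} give
\[
|q_2-q_1|\le C\big(|\pi_0f|+\ell\ve+\ve^2\ell^{-2\beta}\big)\le C\ell^{a/2}\ve.
\]
The Lipschitz constant of $q_2-q_1$ is at most $C\ve\ell^{-\beta}$. The distance from any point to $\{q\ge0\}$ is at most $Cq_-\le C(q_2)_-+C\ve\ell^{-\beta}$. Consequently
\[
|q_2-q_1|\le C\ell^{a/2}\ve+\tfrac12(q_2)_-\qquad\text{on }\R^n.
\]
Let $H_i=H(u|q_i)$. We use the convexity of $e$ in $q$, the inequality $(q_2)_-u\le e(u,q_2)$, and \eqref{CK}:
\[
H_2\le H_1+\int|q_2-q_1|\,|u-(q_2)_+^a|\le H_1+C\ell^{a/2}\ve\,H_2^{1/2}+\tfrac12H_2.
\]
With \eqref{H1} this yields $H_2\le C\ell^a\ve^2$. \qed

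\section{Global solutions with compact support}\label{s9}

To prove Theorem \ref{th2} we must reach the hypotheses of Theorem \ref{th1} in a controlled time. The smoothing effect \cite{BIK,CSV}, finite propagation \cite{CV1} and convergence to the Barenblatt solution \cite{CV2} are known for the solutions constructed in those papers. We need them uniformly over all weak solutions, so we include proofs.

By \eqref{scal} we may assume that $R=1$ and $M=\lambda M_*/\kappa$. This reduction accounts for the form of $T_r$. From now on constants depend only on $n$ and $s$.

\subsection{Bounds for the height and the support}
By \eqref{finite}, $u$ is compactly supported on bounded time intervals, so \eqref{Lp} applies. For $h>0$ the set $\{u>h/2\}$ has measure at most $2M/h$. The integral of $j(x-\cdot)$ over its complement is therefore at least $ch^{2a/n}$. Taking $h=u(x)$ we find, uniformly in $p\ge2$,
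\[
\cE(u^p,u)\ge c\int u^{p+1+2a/n}.
\]
By \eqref{Lp} and Jensen's inequality, $y=(M^{-1}\int u^p)^{1/(p-1)}$ satisfies $y'\le-cy^{2+2a/n}$. Letting $p\to\infty$ we obtain
\[
u(t,x)\le Ct^{-n\lambda}.
\]

Let $R(t)$ be the radius of the smallest ball around the origin that contains the support of $u(t)$. By \eqref{finite}, $R(t)\le3$ for small $t$. The rescaled solutions $\sigma^{n\lambda}u(\sigma t,\sigma^\lambda x)$ are uniformly bounded for $t\ge1$. Applying \eqref{finite} to them gives $R(t)\le R(\sigma)+C\sigma^\lambda$ for $\sigma\le t\le2\sigma$. Summing over dyadic intervals,
\[
R(t)\le3+Ct^\lambda.
\]

We now pass to the variables \eqref{selfsim}, and again write $u$ and $t$. We have shown that $u(t_0+\cdot)\in\cC_L$ for all $t_0\ge0$, with $L=L(n,s)$.

\subsection{Decay of the entropy}
Take $q=\rho$. If $u(x)>U_0(x)$ and $u(y)<U_0(y)$, then $w(y)<0<w(x)$, and so
\[
g(x,y)\ge\tfrac1m\big(U_0(y)^m-u(y)^m\big)\big(u(x)-U_0(x)\big).
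\]
The positive and negative parts of $u-U_0$ have equal mass, and the supports are bounded. Also $e(u,\rho)\le C|u-U_0|$ by \eqref{eint}. Hence
\[
I(u|\rho)\ge c\int(u-U_0)_+\int(U_0-u)_+^m\ge c\,\|u-U_0\|_{L^1}^{1+m}\ge c\,H(u|\rho)^{1+m}.
\]
By Proposition \ref{stable}, $H(u|\rho)$ is nonincreasing and $\int_0^\infty I(u|\rho)\,dt\le C$. It follows that
\begin{equation}\label{decay}
H(u(t)|\rho)\le Ct^{-1/(1+m)}.
\end{equation}
The rate is crude, but only its uniformity matters.

\subsection{Removing the tail}
The radial function $\phi=K\rho_+^a+\frac\kappa2|x|^2$ is $C^1$ and constant in $B$. Outside $\bar B$ it satisfies $\Delta\phi\ge n\kappa$, by \eqref{form}. Its radial derivative there is thus at least $\kappa(|x|-1)$.

Let $\ell=\ell_*/4$, $\nu=\kappa\ell/2$ and $\vartheta=L/\nu$. We apply Lemma \ref{clear} on $[t_0,t_0+\vartheta]$, with $\bar u=\rho_+^a$ and
\[
\zeta=|x|-\max\{1+\ell,\ L-\nu(t-t_0)\}.
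\]
By \eqref{CK} and \eqref{decay}, its smallness conditions hold once $t_0$ exceeds a constant. So for all $t$ beyond a constant, $u(t)$ vanishes for $|x|\ge1+\ell_*/2$, and in particular on $\{\rho<-\ell_*\}$.

\subsection{End of the proof of Theorem \ref{th2}}
We have found $t_*(n,s)$ such that for $t\ge t_*$ the density $u(t)$ is $(\delta(t),\ell_*)$-close to $\rho$. Here $\delta(t)\le\delta_*$ and $\delta(t)\to0$, uniformly over all solutions. We apply Theorem \ref{th1} on every interval $[t,t+2]$ with $t\ge t_*$. It gives the smoothness of $u^{1/a}$ and of $Ku$ up to the free boundary, the law of motion, and the convergence in (iii).

After increasing $t_*$ by a constant, $q-\rho$ is as small as we wish in $C^2$ of space and time. Then $D^2q<0$, and $\nabla q\ne0$ on $\{q=0\}$. This gives (ii) and the smoothness of $\Gamma$. The rescaled front is also nearly at rest, so in the original variables its outward velocity is close to that of the self-similar solution, and hence positive. \qed

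\end{document}
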